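\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\E{\mathbb E}
\def\Pr{\mathbb P}
\def\P{\mathcal P}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\S{\mathcal S}
\def\eps{\varepsilon}

\begin{document}

\title[Correlation statistics for critical orbits]{Correlation statistics for the critical orbit of almost every quadratic map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for Lebesgue almost every $a\in(0,2]$, the critical orbit of $x\mapsto 1-ax^2$ either converges to an attracting cycle or, once unfolded by the invariant measure, has Poissonian correlations of all orders. In the second case its gaps are exponentially distributed. This follows from an approximation theorem for smooth families of interval maps: a marked orbit, regarded as a function of the parameter, is superpolynomially close to a sequence of uniform random variables in which each term is independent of all but its most recent predecessors. The same method gives the exact summability criterion for recurrence of the critical point, and a law of the iterated logarithm for the critical orbit, at almost every non-regular parameter.
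\end{abstract}

\maketitle

\section{Introduction}

A sequence $(u_n)_{n\ge1}$ in $[0,1]$ can be equidistributed and yet look nothing like a random sample at the scale $1/N$ of the average gap between its first $N$ terms. The standard test at this scale uses correlation sums. Write $\langle t\rangle$ for the representative of $t$ modulo one in $[-\frac12,\frac12)$. For $k\ge2$ and a compactly supported $\phi:\R^{k-1}\to\R$, put
$$R_k(\phi,N)=\frac1N\sum_{\substack{1\le n_1,\dots,n_k\le N\\ \text{distinct}}}\phi\big(N\langle u_{n_2}-u_{n_1}\rangle,\dots,N\langle u_{n_k}-u_{n_1}\rangle\big).$$
The sequence has \emph{Poissonian correlations of all orders} if $R_k(\phi,N)\to\int\phi$ for every $k$ and every continuous such $\phi$. Independent uniform points have this property almost surely. The case $k=2$ is Poissonian pair correlation, and all orders together force the gaps to be exponentially distributed \cite[Appendix A]{KR}.

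Rudnick and Zaharescu \cite{RZ} proved this property for almost every orbit of $x\mapsto bx \bmod 1$. Baker and Todd \cite{BT} began the study of general interval maps. They determined the pair correlation statistics of typical orbits under exponential mixing assumptions, which cover Gibbs-Markov maps and the Gauss map. Related Poisson laws along typical orbits appear in \cite{ABC,KKP}. In all of these works the map is fixed and the initial point is random. A different problem arises when the initial point is prescribed and the only randomness is in the map. For the powers $\alpha^n \bmod 1$, with almost every $\alpha>1$, it was solved in \cite{AB,ABTY} by estimating oscillatory integrals.

In this paper we solve it for the critical orbit of the quadratic family,
$$f_a(x)=1-ax^2,\qquad c_n(a)=f_a^n(0),\qquad a\in(0,2].$$
The parameter $a$ is \emph{regular} if $f_a$ has an attracting hyperbolic cycle, which then attracts $0$. By Lyubich's theorem \cite{Lyu}, at almost every other parameter $f_a$ has an absolutely continuous invariant probability measure (\emph{acip}) $\mu_a$. These parameters have positive Lebesgue measure \cite{Jak}. No statement about $\mu_a$-typical points applies to the critical orbit, since the pairs $(a,0)$ form a null set in the plane. Benedicks and Carleson \cite{BC} showed that $(c_n(a))_n$ is distributed according to an acip for a positive measure set of parameters. Avila and Moreira \cite{AM2} proved this for almost every non-regular parameter. As far as we know, nothing has been proved about the spacings of the critical orbit, even at the level of pair correlations.

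\subsection{Definitions and main theorems}

As usual, we first unfold the sequence by applying the distribution function of its limiting measure. This cannot be avoided here: the density of $\mu_a$ is not square integrable (Remark \ref{rem:L2}).

\begin{maintheorem}\label{thm:A}
For Lebesgue almost every non-regular $a\in(0,2]$, the sequence $u_n=\mu_a([-1,c_n(a)])$ has Poissonian correlations of all orders. In particular, if $u_{(1)}\le\dots\le u_{(N)}$ are its first $N$ terms in increasing order, then for all $s>0$,
$$\lim_{N\to\infty}\frac1N\#\Big\{i<N:u_{(i+1)}-u_{(i)}>\frac sN\Big\}=e^{-s}.$$
\end{maintheorem}

Some parameters must be excluded: at $a=2$ there is an acip, but the critical orbit is finite.

Theorem \ref{thm:A} comes from a result about general families. Let $A$ and $I$ be compact intervals. Let $(a,x)\mapsto T_a(x)$ be a $C^2$ map $A\times I\to I$, and let $x_0:A\to I$ be $C^2$. Put
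$$x_n(a)=T_a^n(x_0(a)),\qquad D_n(a)=(T_a^n)'(x_0(a)),$$
and write $x_n'$ for the derivative of $x_n$ in $a$. We use $\lambda_W$ for normalised Lebesgue measure on an interval $W$, and $\|\nu-\nu'\|=\sup_E|\nu(E)-\nu'(E)|$.

\begin{definition}
Let $Q\ge2$ be an integer. A parameter $b\in A$ is \emph{$Q$-admissible} if there are an interval $K_b$ with $T_b(K_b)\subset K_b$ and a $T_b$-invariant probability measure $\nu_b$ on $K_b$ such that, at the parameter $b$:
\begin{itemize}
\item[(A1)] $|D_n|\ge Q^{-1}e^{n/Q}$ and $|T_b'(x_n)|\ge(n+2)^{-Q}$ for $n\ge0$;
\item[(A2)] $|x_n'|\ge |D_n|/Q$ and $B(x_n,n^{-Q})\subset K_b$ for $n\ge Q$;
\item[(A3)] $|E|/Q\le\nu_b(E)\le Q|E|^{1/Q}$ for all Borel sets $E\subset K_b$;
\item[(A4)] $\|(T_b^n)_*\lambda_W-\nu_b\|\le Q|W|^{-1}e^{-n/Q}$ for all intervals $W\subset K_b$ and $n\ge0$.
\end{itemize}
It is \emph{admissible} if it is $Q$-admissible for some $Q$.
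\end{definition}

These conditions ask for expansion, slow recurrence, transversality and exponential mixing. Each concerns the single parameter $b$, and nothing is assumed about the dynamics at nearby parameters. By (A2) and (A4), $\nu_b$ is determined by $b$. We let $F_b$ be its distribution function, and set
$$L_n=1+\lfloor(\log n)^4\rfloor.$$

\begin{maintheorem}\label{thm:B}
For admissible $a$, let $u_n(a)=F_a(x_n(a))$.
\begin{itemize}
\item[(a)] Give $A\times[0,1]^{\N}$ the product of normalised Lebesgue measures. On this space there are random variables $U_1,U_2,\dots$ such that each $U_n$ is uniformly distributed on $[0,1]$ and independent of $(U_i)_{i\le n-L_n}$, with the following property. For every admissible $a$, all sufficiently large $n$ and all $\omega\in[0,1]^{\N}$,
$$|u_n(a)-U_n(a,\omega)|\le e^{-(\log n)^2}.$$
\item[(b)] For almost every admissible $a$, the sequence $(u_n(a))_n$ has Poissonian correlations of all orders.
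\end{itemize}
\end{maintheorem}

The method answers two further questions about the critical orbit. The first is how closely it returns to the critical point. Avila and Moreira \cite{AM1} decided when $|c_n|\le n^{-\gamma}$ holds infinitely often, for $\gamma\neq1$. Bylund \cite{Byl} obtained infinitely many solutions of $|c_n|\le\delta_n$ under a strengthened divergence condition, which includes $\delta_n=1/n$. We give the exact criterion.

\begin{maintheorem}\label{thm:C}
Let $(\delta_n)_n$ be a non-increasing sequence of positive numbers. For almost every non-regular $a$, the inequality $|c_n(a)|\le\delta_n$ has infinitely many solutions if and only if $\sum_n\delta_n=\infty$.
\end{maintheorem}

The second concerns Birkhoff sums. Almost sure invariance principles in the parameter are due to Schnellmann \cite{Sch} for piecewise expanding families, and to Aspenberg, Baladi and Persson \cite{ABP} for positive measure sets of quadratic maps near Misiurewicz parameters. We obtain the law of the iterated logarithm at almost every non-regular parameter.

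\begin{maintheorem}\label{thm:D}
Let $\varphi:[-1,1]\to\R$ be Lipschitz. For almost every non-regular $a$,
$$\limsup_{N\to\infty}\frac{\sum_{n=1}^N\varphi(c_n(a))-N\int\varphi\,d\mu_a}{\sqrt{2N\log\log N}}=\sigma_a,$$
where $\sigma_a^2=\lim_N\frac1N\operatorname{Var}_{\mu_a}\big(\sum_{n<N}\varphi\circ f_a^n\big)$.
\end{maintheorem}

Comparing parameter and phase derivatives goes back to \cite{Jak,BC}, and our distortion estimate is of the type used by Tsujii \cite{Tsu}. Martingales on partitions of the parameter interval are used in \cite{Sch,ABP}, following Philipp and Stout \cite{PS}. The new point is that we exclude no parameters and need no uniformity over a Cantor set. The variables $U_n$ are built on the whole parameter interval, where their independence holds by construction. Admissibility is used afterwards, one parameter at a time, to identify their values. The division of index tuples into well separated and not well separated ones follows \cite{BT}.

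\textit{Structure of the paper:} Section \ref{sec:approx} proves Theorem \ref{thm:B}(a) and Section \ref{sec:corr} proves Theorem \ref{thm:B}(b). In Section \ref{sec:apps} we check that the quadratic family is covered, and prove Theorems \ref{thm:A}, \ref{thm:C} and \ref{thm:D}.

\textit{Notation:} We write $\Pr=\lambda_A$, and $\Pr_J=\lambda_J$ for an interval $J\subset A$. We fix $\Gamma\ge2$ bounding the first and second derivatives of $(a,x)\mapsto T_a(x)$ and of $x_0$. In Section \ref{sec:approx}, the positive constants $C,c$, the implied constants, and the meaning of ``$n$ large'' depend only on the family and on $Q$.

\section{The approximation theorem: conditioning and distortion}\label{sec:approx}

\subsection{A conditioning argument}

For $n\ge1$ let
$$\eps_n=e^{-(\log n)^3}.$$
A \emph{dyadic interval} is a subinterval of $A$ obtained by repeated bisection; endpoints are assigned so that each generation partitions $A$. Call a dyadic interval \emph{$n$-small} if its length, and the oscillation on it of each of $x_0,\dots,x_n$, are at most $\eps_n$.

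All sufficiently short dyadic intervals are $n$-small, so the maximal $n$-small intervals form a finite partition $\P_n$ of $A$. An $(n+1)$-small interval is $n$-small, so $\P_{n+1}$ refines $\P_n$. Let $\P_n(a)$ be the element containing $a$, and let $\F_n$ be the $\sigma$-algebra generated by $\P_n$. For $n\le0$ we take the trivial partition. Let $\hat x_n(a)$ be the value of $x_n$ at the midpoint of $\P_n(a)$. Then $\hat x_n$ is $\F_n$-measurable and
\begin{equation}\label{eq:hat}
|\hat x_n-x_n|\le\eps_n .
\end{equation}

The following proposition is the basis of everything in the paper. It says that, conditionally on $\F_n$, the orbit soon looks like a stationary orbit of one fixed map.

\begin{proposition}\label{prop:cond}
Let $b$ be $Q$-admissible, let $n$ be large, and let $J=\P_n(b)$. For every integer $m\in[(\log n)^4,\sqrt n]$ there is a measurable map $y:J\to K_b$ such that
$$\|y_*\Pr_J-\nu_b\|\le\eps_n^{1/2},$$
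and $|x_{n+m+i}(a)-T_b^i(y(a))|\le\eps_n$ for all $a\in J$ and $0\le i\le\sqrt n$.
\end{proposition}

\subsection{Distortion estimates}

Fix a $Q$-admissible $b$ and put $M_n=\max_{j\le n}|D_j(b)|$. We first use mixing to show that the derivative never falls far below its previous maximum.

\begin{lemma}\label{lem:max}
For $n$ large, $|D_n(b)|\ge M_n\,e^{-C(\log n)^2}$.
\end{lemma}

\begin{proof}
We work at the parameter $b$ and write $T=T_b$. Choose $j\le n$ with $|D_j|=M_n$, and put $m=n-j$. Since $\Gamma^j\ge M_n\ge Q^{-1}e^{n/Q}$, we have $j\ge Q$. So by (A2) the interval $W=B(x_j,n^{-Q-2})$ lies in $K_b$. By the choice of $j$,
$$|(T^i)'(x_j)|\le1\qquad(0\le i\le m).$$

We claim that $|(T^i)'|\le2$ on $W$ for $i\le m$. Suppose this holds for all indices below $i$. For $z\in W$ and $l<i$ we then have $|T^lz-x_{j+l}|\le2n^{-Q-2}$. By (A1),
$$\left|\frac{T'(T^lz)}{T'(x_{j+l})}\right|\le1+Cn^{-2}.$$
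Multiplying over $l<i$ proves the claim for $i$.

Hence $|T^mW|\le2|W|$, and (A3) gives $\nu_b(T^mW)\le\frac12$. The measure $T^m_*\lambda_W$ is carried by $T^mW$, so (A4) forces $Q|W|^{-1}e^{-m/Q}\ge\frac12$. Thus $m\le C\log n$. Finally, $|D_n|\ge M_n(n+2)^{-Qm}$ by (A1).
\end{proof}

\begin{lemma}\label{lem:dist}
Let $n$ be large, $J=\P_n(b)$ and $W=x_n(J)$. Then
$$|J|\le Ce^{-n/Q},\qquad W\subset K_b,\qquad |W|\ge\eps_n^2,$$
and $x_n'(a)=x_n'(b)\big(1+O(\eps_n^{2/3})\big)$ for $a\in J$.
\end{lemma}

\begin{proof}
Write $\eps=\eps_n$. By the chain rule, whenever $D_j(a)\ne0$,
\begin{equation}\label{eq:theta}
\Theta_j(a):=\frac{x_j'(a)}{D_j(a)}=x_0'(a)+\sum_{i=0}^{j-1}\frac{(\partial_aT_a)(x_i(a))}{D_{i+1}(a)}.
\end{equation}
By (A1) and (A2), $|\Theta_j(b)|\le C$ for all $j$, and $|\Theta_j(b)|\ge1/Q$ for $j\ge Q$.

Let $J^*=A\cap B(b,3Q\eps/M_n)$. Let $J'$ be the largest subinterval of $J^*$ containing $b$ on which $|x_j(a)-x_j(b)|\le\eps^{3/4}$ for all $j\le n$. For $a\in J'$ and $j\le n$, (A1) gives
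$$\frac{T_a'(x_j(a))}{T_b'(x_j(b))}=1+O(n^Q\eps^{3/4}),\qquad\text{and so}\qquad\frac{D_j(a)}{D_j(b)}=1+O(\eps^{2/3}).$$
Since $\sum_i|D_i(b)|^{-1}\le C$, it follows from \eqref{eq:theta} that $\Theta_j(a)=\Theta_j(b)+O(\eps^{2/3})$. Therefore
\begin{equation}\label{eq:deriv}
x_j'(a)=D_j(b)\big(\Theta_j(b)+O(\eps^{2/3})\big)\qquad(a\in J',\ j\le n).
\end{equation}
In particular $|x_j'|\le C_1M_n$ on $J'$, for a constant $C_1\ge1$. So on $J'$ we have the better bound $|x_j(a)-x_j(b)|\le3QC_1\eps<\frac12\eps^{3/4}$. By continuity, $J'=J^*$.

It follows that a dyadic interval containing $b$ is $n$-small if its length is at most $\eps/(C_1M_n)$. Hence $|J|\ge\eps/(2C_1M_n)$.

In the other direction, take $j\le n$ with $|D_j(b)|=M_n$. As before $j\ge Q$, so $|x_j'|\ge M_n/(2Q)$ on $J^*$ by \eqref{eq:deriv}. If $J$ were not contained in $J^*$, then $x_j$ would oscillate by at least $3\eps/2$ on $J$, which is impossible. So $J\subset J^*$. This gives the bound on $|J|$, and \eqref{eq:deriv} gives the estimate for $x_n'$.

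Since $J$ is $n$-small, $W$ lies within $\eps$ of $x_n(b)$, so $W\subset K_b$ by (A2). Lastly, Lemma \ref{lem:max} gives
$$|W|\ge\frac{|J|\,|D_n(b)|}{2Q}\ge c\,\eps\,e^{-C(\log n)^2}\ge\eps^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cond}]
Put $y(a)=T_b^m(x_n(a))$. By Lemma \ref{lem:dist}, $x_n$ is monotone on $J$ and $\|(x_n)_*\Pr_J-\lambda_W\|\le C\eps_n^{2/3}$. By (A4),
$$\|(T_b^m)_*\lambda_W-\nu_b\|\le Q\eps_n^{-2}e^{-(\log n)^4/Q}\le\eps_n.$$
This proves the first assertion. For the second, let $d_l=|x_{n+l}(a)-T_b^l(x_n(a))|$. Then $d_0=0$ and $d_{l+1}\le\Gamma d_l+\Gamma|a-b|$. So for $l\le2\sqrt n$,
$$d_l\le2\Gamma^l|J|\le C\Gamma^{2\sqrt n}e^{-n/Q}\le\eps_n.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}(a)}

Let $V_1,V_2,\dots$ be the coordinates on $[0,1]^{\N}$, and let $\G_n$ be generated by $\F_n$ and $(V_i)_{i\le n}$. Write $n'=n-L_n$. Let $G_n(t)=\Pr(\hat x_n\le t\mid\F_{n'})$, and define
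$$U_n=(1-V_n)\,G_n(\hat x_n-)+V_n\,G_n(\hat x_n).$$
This is the randomised distributional transform; see \cite{Rue}. On an element of $\P_{n'}$, the variable $\hat x_n$ takes finitely many values. When it takes the value $t$, the variable $U_n$ is uniform on $[G_n(t-),G_n(t)]$, and the length of this interval is the conditional probability of that value. So $U_n$ is uniform on $[0,1]$ conditionally on each element of $\P_{n'}$. It does not involve $V_i$ for $i\neq n$. Hence
\begin{equation}\label{eq:indep}
U_n\text{ is uniform, $\G_n$-measurable and independent of }\G_{n-L_n}.
\end{equation}

Now let $b$ be $Q$-admissible and $n$ large. Apply Proposition \ref{prop:cond} at time $n'$, with $m=L_n$. By \eqref{eq:hat} we have $|\hat x_n-y|\le2\eps_{n'}$ on $\P_{n'}(b)$. So on this interval, by (A3),
$$\sup_t|G_n(t)-F_b(t)|\le\eps_{n'}^{1/2}+Q(2\eps_{n'})^{1/Q}.$$
The same bound holds for $G_n(t-)$, since $F_b$ is continuous. Using \eqref{eq:hat} and (A3) once more,
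$$|U_n(b,\omega)-F_b(x_n(b))|\le C\eps_{n'}^{1/Q}\le e^{-(\log n)^2}.\qed$$

\section{Correlations: a martingale argument}\label{sec:corr}

Given $N$, put $L=L_N$. A tuple $n_1<\dots<n_k$ is \emph{well separated} if $n_{i+1}-n_i\ge L$ for all $i$. Such tuples can be handled using only \eqref{eq:indep}. The others require an estimate on early returns.

\subsection{Well separated indices}

\begin{lemma}\label{lem:cluster}
Almost surely, for all large $N$, every arc of $\R/\mathbb Z$ of length $1/N$ contains at most $(\log N)^6$ of the points $U_1,\dots,U_N$.
\end{lemma}

\begin{proof}
By \eqref{eq:indep}, the $U_n$ with $n\le N$ in a fixed residue class modulo $L$ are independent and uniform. Let $t=\lceil\log N\rceil$. The probability that a given class has at least $t$ points in a given arc $[i/N,(i+1)/N]$ is at most $\binom Nt N^{-t}\le1/t!$. This decays faster than any power of $N$. We sum over the classes and arcs and apply the Borel-Cantelli lemma. Then every arc of length $1/N$ contains at most $2Lt\le(\log N)^6$ points.
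\end{proof}

For a compactly supported Lipschitz function $\phi$ on $\R^{k-1}$ and $m\le N$, let
$$S_k(\phi,m)=\sum_{\substack{n_1<\dots<n_k\le m\\ \text{well separated}}}\phi\big(N\langle U_{n_2}-U_{n_1}\rangle,\dots,N\langle U_{n_k}-U_{n_1}\rangle\big).$$
We suppress the dependence on $N$. When $k=1$, $\phi$ is a constant and $\int\phi$ means that constant.

\begin{proposition}\label{prop:sep}
For each $k$ and $\phi$, almost surely
$$\max_{0\le m\le N}\left|S_k(\phi,m)-\frac{m^k}{k!\,N^{k-1}}\int\phi\right|=O(N^{2/3}).$$
\end{proposition}

\begin{proof}
We use induction on $k$. The case $k=1$ is an identity. For $k\ge2$, group the terms by their last index:
$$S_k(\phi,m)=\sum_{n\le m}h_n(U_n).$$
Here $h_n(z)$ is the sum, over well separated tuples $n_1<\dots<n_{k-1}\le n-L$, of
$$\phi\big(N\langle U_{n_2}-U_{n_1}\rangle,\dots,N\langle U_{n_{k-1}}-U_{n_1}\rangle,N\langle z-U_{n_1}\rangle\big).$$
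The random function $h_n$ is $\G_{n-L}$-measurable. Let $\bar\phi$ be the integral of $\phi$ in its last variable. For $N$ large,
\begin{equation}\label{eq:mean}
\int_0^1h_n(z)\,dz=\frac1N\,S_{k-1}\big(\bar\phi,(n-L)_+\big).
\end{equation}

Put $H=(\log N)^{6k}$. Let $\tilde h_n=h_n$ if $\sup|h_n|\le H$, and $\tilde h_n=0$ otherwise. By Lemma \ref{lem:cluster}, almost surely for all large $N$ we have $\tilde h_n=h_n$ for all $n\le N$.

By \eqref{eq:indep}, as $n$ runs through a residue class modulo $L$, the variables $\tilde h_n(U_n)-\int\tilde h_n$ are martingale differences bounded by $2H$. By Azuma's inequality, a given partial sum exceeds $N^{3/5}$ in absolute value with probability at most $2\exp(-N^{1/5}/8H^2)$. We sum over the partial sums and the $L$ classes, and apply the Borel-Cantelli lemma. Almost surely for all large $N$,
$$\max_{m\le N}\left|S_k(\phi,m)-\sum_{n\le m}\int_0^1h_n\right|\le LN^{3/5}\le N^{2/3}.$$
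By \eqref{eq:mean} and the inductive hypothesis for $\bar\phi$,
\begin{align*}
\sum_{n\le m}\int_0^1h_n&=\sum_{n\le m}\frac{(n-L)_+^{k-1}}{(k-1)!\,N^{k-1}}\int\phi+O(N^{2/3})\\
&=\frac{m^k}{k!\,N^{k-1}}\int\phi+O(N^{2/3}).\qedhere
\end{align*}
\end{proof}

\subsection{Not well separated indices}

The next lemma is a weak form of the early return property of \cite{BT}. The device of passing to a multiple of the return time is Collet's \cite{Col}.

\begin{lemma}\label{lem:early}
There are $C,c>0$, depending only on the family and $Q$, such that for $Q$-admissible $b$, all $j\ge1$ and all $r>0$,
$$\nu_b\{z:|T_b^jz-z|\le r\}\le Cr^c.$$
\end{lemma}

\begin{proof}
We may assume that $r$ is small. Write $T=T_b$, and put
$$t=\frac{\log(1/r)}{8\log\Gamma},\qquad\eta=e^{-t/2Q}.$$
Then $\eta$ is a fixed positive power of $r$, and $\eta\ge r^{1/2}$.

Suppose first that $j\ge t$, and let $E_j=\{z\in K_b:|T^jz-z|\le r^{1/2}\}$. Partition $K_b$ into intervals $W$ with $\eta\le|W|\le2\eta$. If $z\in W\cap E_j$, then $T^jz$ lies within $\eta$ of $W$. So (A3) and (A4) give
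$$\lambda_W(E_j)\le Q(4\eta)^{1/Q}+Q\eta^{-1}e^{-t/Q}\le C\eta^{1/Q}.$$
Hence $|E_j|\le C\eta^{1/Q}$, and $\nu_b(E_j)\le Cr^c$ by (A3).

If $j<t$, choose a multiple $j'$ of $j$ in $[t,2t]$. When $|T^jz-z|\le r$, the triangle inequality gives $|T^{j'}z-z|\le j'\Gamma^{j'}r\le r^{1/2}$. So $z\in E_{j'}$, and the first case applies.
\end{proof}

Call $n$ an \emph{early return} for $a$ if $|x_{n+j}(a)-x_n(a)|\le n^{-1/2}$ for some $1\le j\le(\log n)^5$.

\begin{proposition}\label{prop:early}
For almost every admissible $a$ there is $\gamma>0$ such that the number of early returns $n\le N$ is $O(N^{1-\gamma})$.
\end{proposition}

\begin{proof}
Fix $Q$ and write $n'=n-L_n$. Let $Z_n$ be the set of $a$ for which $n$ is an early return and $\P_{n'}(a)$ contains a $Q$-admissible parameter. Suppose $J\in\P_{n'}$ contains such a parameter $b$. By Proposition \ref{prop:cond} and Lemma \ref{lem:early}, for $n$ large,
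$$\Pr_J(Z_n)\le\eps_{n'}^{1/2}+\sum_{j\le(\log n)^5}\nu_b\{z:|T_b^jz-z|\le2n^{-1/2}\}\le Cn^{-2\gamma},$$
where $\gamma\in(0,1)$ depends only on the family and $Q$. So $\Pr(Z_n)\le Cn^{-2\gamma}$, and $\sum_nn^{\gamma-1}\mathbf 1_{Z_n}$ is finite almost everywhere. For $Q$-admissible $a$, the number of early returns up to $N$ is at most $N^{1-\gamma}$ times this sum. Now take the union over $Q$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}(b)}

There is a countable family of compactly supported Lipschitz functions such that any continuous compactly supported function lies between two members whose integrals are arbitrarily close. So it suffices to treat one Lipschitz $\phi$. With $y_1=0$, define
$$\phi^*(y_2,\dots,y_k)=\sum_{\pi}\phi(y_{\pi(2)}-y_{\pi(1)},\dots,y_{\pi(k)}-y_{\pi(1)}),$$
where $\pi$ runs over the permutations of $\{1,\dots,k\}$. Then $\int\phi^*=k!\int\phi$, and for $N$ large,
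\begin{equation}\label{eq:sym}
NR_k(\phi,N)=\sum_{n_1<\dots<n_k\le N}\phi^*\big(N\langle u_{n_2}-u_{n_1}\rangle,\dots,N\langle u_{n_k}-u_{n_1}\rangle\big).
\end{equation}

By Fubini's theorem, for almost every $a$ we can fix $\omega$ such that Lemma \ref{lem:cluster}, and Proposition \ref{prop:sep} for $\phi^*$, hold at $(a,\omega)$. Take such an $a$ which is admissible and satisfies Proposition \ref{prop:early}. Constants may now depend on $a$, $\omega$ and $\phi$.

Let $n_*=\exp\sqrt{2\log N}$, so that $n_*=N^{o(1)}$. By part (a), $|u_n-U_n|\le N^{-2}$ for $n>n_*$. Together with Lemma \ref{lem:cluster}, this gives:
\begin{equation}\label{eq:cluster}
\text{every arc of length $1/N$ contains at most $N^{o(1)}$ of }u_1,\dots,u_N.
\end{equation}
So each index occurs in at most $N^{o(1)}$ non-zero terms of \eqref{eq:sym}. The same is true of $S_k(\phi^*,N)$.

We compare the well separated part of \eqref{eq:sym} with $S_k(\phi^*,N)$. Tuples with an index at most $n_*$ contribute $N^{o(1)}$ to each sum. Of the other tuples, at most $N^{1+o(1)}$ give a non-zero term in either sum, and for each of these the two terms differ by $O(1/N)$. So by Proposition \ref{prop:sep} the well separated part equals $N\int\phi+O(N^{2/3})$.

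A non-zero term which is not well separated has indices $n$ and $n+j$ with $1\le j<L$ and $|\langle u_{n+j}-u_n\rangle|\le C/N$. At least one of the following holds.
\begin{itemize}
\item $n\le\sqrt N$.
\item $u_n$ is within $C/N$ of $0$ or $1$.
\item $n>\sqrt N$ and $|u_{n+j}-u_n|\le C/N$.
\end{itemize}
The second case occurs for at most $N^{o(1)}$ values of $n$, by \eqref{eq:cluster}. In the third, the lower bound in (A3) gives $|x_{n+j}-x_n|\le C/N$, so $n$ is an early return. Hence all these terms contribute at most $(\sqrt N+N^{1-\gamma})N^{o(1)}=o(N)$. This completes the proof.\qed

\section{Applications}\label{sec:apps}

\subsection{The quadratic family}

We write $f=f_a$ and $\mu=\mu_a$ when the parameter is clear, and constants may depend on it. We use the following results.

\begin{itemize}
\item[(Q1)] \cite[Theorems A and B]{AM1} For almost every non-regular $a$, the map $f$ is Collet-Eckmann, that is $\liminf_n\frac1n\log|(f^n)'(c_1)|>0$, and
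$$\limsup_{n\to\infty}\frac{-\log|c_n|}{\log n}=1.$$
\item[(Q2)] \cite{Lev} If the series $\sum_{n\ge0}1/(f^n)'(c_1)$ converges absolutely, then its sum is non-zero.
\item[(Q3)] \cite{NvS,KN,MS} A Collet-Eckmann quadratic map has a unique acip $\mu$, and $\mu(E)\le C|E|^{1/2}$ for all Borel sets $E$. Its support is a cycle of intervals $K_1,\dots,K_p$ with disjoint interiors, where $K_i$ has endpoints $c_i$ and $c_{i+p}$, and $0$ is interior to $K:=K_p$. The map $g=f^p:K\to K$ is unimodal and topologically exact, and it is mixing for $\nu=p\mu|_K$.
\item[(Q4)] \cite{BLS} On some interval $\Delta\subset K$, the map $g$ induces a full branched uniformly expanding Markov map with bounded distortion, whose return time has exponential tails.
\end{itemize}

Let $\S$ be the set of non-regular parameters satisfying the conclusions of (Q1), and let $\S_p$ be the subset with period $p$ in (Q3). For $a\in\S$ the critical orbit is infinite, so the intervals $K_i$ are disjoint, and $|c_n|\ge cn^{-2}$ for all $n\ge1$.

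For the rest of the paper we fix $p$ and take
$$A=[0,2],\qquad I=[-1,1],\qquad T_a=f_a^p,\qquad x_0(a)=c_p(a).$$
Thus $x_n=c_{p(n+1)}$.

\begin{lemma}\label{lem:adm}
Every $a\in\S_p$ is admissible, with $K_a=K$ and $\nu_a=\nu$.
\end{lemma}

\begin{proof}
Condition (A1) follows from (Q1) and the chain rule.

For (A2), note that $z_n=ac_n$ is the critical orbit of $z\mapsto a-z^2$. Differentiating this recursion in $a$ gives
$$\frac{z_{n+1}'}{(f^n)'(c_1)}=\sum_{j=0}^n\frac1{(f^j)'(c_1)}.$$
The right hand side has a non-zero limit by (Q2). Since $z_n'=c_n+ac_n'$, the ratio $x_n'/D_n$ has a non-zero limit too.

Next, on $K$ the map $g$ takes the value $c_p$ only at its non-degenerate critical point $0$. It takes the value $c_{2p}$ only at $c_p$, because $c_{3p}\ne c_{2p}$, and $g'(c_p)\neq0$. So for $z\in K$,
$$|g(z)-c_p|\ge cz^2,\qquad|g(z)-c_{2p}|\ge c|z-c_p|.$$
For $n\ge2$ this gives $\operatorname{dist}(x_n,\partial K)\ge c\min(x_{n-1}^2,x_{n-2}^2)\ge cn^{-4}$, which completes (A2).

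The upper bound in (A3) is part of (Q3). By (Q4) the density of $\nu$ is bounded below on $\Delta$. Choose $l$ with $g^l(\Delta)=K$. As $\nu$ is invariant and $(g^l)'$ is bounded, the density is bounded below on $K$.

Condition (A4) is a form of the exponential mixing proved in \cite{KN}. We deduce it from (Q4). Let $q$ be the greatest common divisor of the return times. By Young's theorem \cite[Theorem 2]{You}, there is $\theta<1$ such that for Lipschitz probability densities $\psi$ on $\Delta$, the measures $g^{qn}_*(\psi\,dx)$ lie within $C\theta^n\|\psi\|_{\mathrm{Lip}}$ of a $g^q$-invariant acip on $K$. This acip is $\nu$, because $\nu$ is mixing and has positive density.

A density $\psi$ of bounded variation is within $C\theta^{n/2}\|\psi\|_{BV}$ in $L^1$ of a density with Lipschitz norm at most $C\theta^{-n/2}\|\psi\|_{BV}$. So for such $\psi$ the distance to $\nu$ is at most $C\theta^{n/2}\|\psi\|_{BV}$. Finally, partition $K$ into finitely many intervals, each a monotone image under $g^l$ of a subinterval of $\Delta$. Pulling back along these branches writes $\lambda_W=g^l_*(\psi\,dx)$, with $\psi$ supported in $\Delta$ and $\|\psi\|_{BV}\le C/|W|$. The distance to $\nu$ does not increase under $g_*$, so (A4) follows.
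\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $v_m=F_a(x_m)$. By Lemma \ref{lem:adm} and Theorem \ref{thm:B}, for almost every $a\in\S_p$ the sequence $(v_m)_m$ has Poissonian correlations of all orders and satisfies \eqref{eq:cluster}.

For $1\le i\le p$, the map $f^{p-i}:K_i\to K$ is a homeomorphism which carries $\mu|_{K_i}$ to $\mu|_K$ and $c_{pm+i}$ to $x_m$. Hence $u_{pm+i}=\alpha_i(v_m)$, where the $\alpha_i$ are affine maps of slope $\pm1/p$ whose images tile $[0,1]$.

Let $\phi$ be Lipschitz and $N=pM$. The tuples lying in one tile contribute $M\big(\int\phi+o(1)\big)$ to $NR_k(\phi,N)$, by the result for $(v_m)_m$ applied to $\phi(\pm\,\cdot)$. Tuples within $C/N$ of an endpoint of a tile contribute at most $N^{o(1)}$, by \eqref{eq:cluster}. So $R_k(\phi,N)\to\int\phi$ along multiples of $p$. By \eqref{eq:cluster} again, changing $N$ by at most $p$ changes $NR_k(\phi,N)$ by at most $N^{o(1)}$. We take the union over $p$. The statement about gaps follows from \cite[Appendix A]{KR}.
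\end{proof}

\subsection{Recurrence of the critical point}

Write $B_\delta=[-\delta,\delta]$. We need to know that visits to $B_\delta$ do not cluster.

\begin{lemma}\label{lem:rec}
Let $a\in\S$. For all small $\delta>0$ and all $i\ge1$,
$$c\delta\le\mu(B_\delta)\le C\delta,\qquad\mu(B_\delta\cap f^{-i}B_\delta)\le C\delta^{4/3}.$$
\end{lemma}

\begin{proof}
By the proof of Lemma \ref{lem:adm} and invariance, the density of $\mu$ is bounded below on its support. This gives the lower bound. By invariance and (Q3),
\begin{equation}\label{eq:half}
\mu(E)\le\mu(fE)\le C|fE|^{1/2}.
\end{equation}
The interval $V=f(B_\delta)$ has length $a\delta^2$ and has $c_1$ as an endpoint. So $\mu(B_\delta)\le C\delta$.

Let $m$ be least such that $|(f^m)'(c_1)|\delta^2\ge\delta^{1/10}$. Then $m\le C\log(1/\delta)$. For $j\le m$ we have
$$|(f^j)'(c_1)|\,|V|\le C\delta^{1/10},\qquad|c_{j+1}|\ge c(\log(1/\delta))^{-2}.$$
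An induction on $j\le m$, as in Lemma \ref{lem:max}, shows that $(f^j)'/(f^j)'(c_1)$ lies in $[\frac12,2]$ on $V$, and that $f^jV$ lies within $C\delta^{1/10}$ of $c_{j+1}$. In particular $B_\delta\cap f^{-i}B_\delta$ is empty for $i\le m+1$.

Suppose $i>m+1$. The interval $f^mV$ lies in the support of $\mu$ and has length at least $c\delta^{1/10}$. Also
$$|f^mV\cap f^{-(i-1-m)}B_\delta|\le C\mu(f^{-(i-1-m)}B_\delta)=C\mu(B_\delta)\le C\delta.$$
By bounded distortion, $|V\cap f^{-(i-1)}B_\delta|\le C\delta^{9/10}|V|\le C\delta^{29/10}$. Now apply \eqref{eq:half}.
\end{proof}

\begin{remark}\label{rem:L2}
The lemma gives $\mu([1-r,1])\ge c\sqrt r$. By the Cauchy-Schwarz inequality the density $\rho$ satisfies $\int_{1-r}^1\rho^2\ge c$ for all small $r$. So the constant $\int\rho^2$, which normalises the pair correlations of acips in \cite{BT}, is infinite here.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:C}]
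We work on $\S_p$ and put $r_n=\delta_{p(n+1)}$. By monotonicity, $\sum r_n$ and $\sum\delta_n$ converge or diverge together.

\textbf{The convergent case.} The intervals $K_1,\dots,K_{p-1}$ are bounded away from $0$, so it is enough to consider the events $|x_n|\le r_n$. Fix $Q$. Let $\Lambda$ be the set of $Q$-admissible $b\in\S_p$ with $\nu_b(B_\delta)\le Q\delta$ for all $\delta$. Write $n'=n-L_n$. If $J\in\P_{n'}$ meets $\Lambda$, then Proposition \ref{prop:cond} gives, for $n$ large,
$$\Pr_J(|x_n|\le r_n)\le Q(r_n+\eps_{n'})+\eps_{n'}^{1/2}.$$
This is summable. By the Borel-Cantelli lemma, almost every $a\in\Lambda$ has only finitely many solutions. As $Q$ varies, these sets cover $\S_p$, by Lemmas \ref{lem:adm} and \ref{lem:rec}.

\textbf{The divergent case.} The sequence $\min(r_n,n^{-1/2})$ still has divergent sum. Otherwise, being non-increasing and summable, it would be $o(1/n)$, and so equal to $r_n$ eventually. Also $|x_n|>n^{-2}$ eventually, by (Q1). Replacing $r_n$ by $\max\big(n^{-2},\min(r_n,n^{-1/2})\big)$, we may therefore assume that $n^{-2}\le r_n\le n^{-1/2}$.

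Choose $n_1$ large, and define $\ell_j=L_{n_j}$, $n_{j+1}=n_j+2\ell_j$ and $s_j=r_{n_{j+1}}$. Let $Y_j$ be the event that $|\hat x_n|\le s_j/2$ for some $n\in[n_j+\ell_j,n_{j+1})$. It belongs to $\F_{n_{j+1}}$, and by \eqref{eq:hat} it implies $|x_n|\le r_n$ for that $n$.

Fix $b\in\S_p$, and apply Proposition \ref{prop:cond} at time $n_j$ with $m=\ell_j$. For $j$ large, $Y_j$ occurs whenever $T_b^iy\in B_{s_j/4}$ for some $0\le i<\ell_j$. By Bonferroni's inequality and Lemma \ref{lem:rec},
$$\Pr(Y_j\mid\F_{n_j})(b)\ge c\,\ell_js_j-C\ell_j^2s_j^{4/3}-\eps_{n_j}^{1/2}\ge\tfrac c2\,\ell_js_j$$
for all large $j$. Since $\ell_{j+1}\le2\ell_j$ and $(r_n)_n$ is non-increasing, $\sum_j\ell_js_j=\infty$. By L\'evy's conditional Borel-Cantelli lemma \cite[Corollary 2.3]{HH}, infinitely many $Y_j$ occur at almost every $b\in\S_p$.
\end{proof}

\subsection{The law of the iterated logarithm}

We use Stout's theorem \cite{Sto}. Let $(d_j)_j$ be martingale differences whose accumulated conditional variances $s_j^2$ tend to infinity almost surely. Suppose that $|d_j|\le\kappa_js_j(2\log\log s_j^2)^{-1/2}$, with predictable $\kappa_j\to0$. Then almost surely
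$$\limsup_j\frac{d_1+\dots+d_j}{s_j(2\log\log s_j^2)^{1/2}}=1.$$
The limit defining $\sigma_a^2$ exists by exponential decay of correlations \cite{KN}. For $a\in\S_p$ it is unchanged if $\mu_a$ is replaced by $\nu_a$, since shifting a Birkhoff sum by fewer than $p$ steps changes it by $O(1)$.

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $\psi_n(a)=\sum_{i<p}\varphi(f_a^i(x_n(a)))$, and let $\hat\psi_n(a)$ be its value at the midpoint of $\P_n(a)$. Then $|\psi_n-\hat\psi_n|\le C\eps_n$, which is summable.

Put $n_j=\lfloor j^{3/2}\rfloor$ and $m_j=L_{n_j}$. For $j$ large, let $\zeta_j$ be the sum of $\hat\psi_n$ over $[n_j,n_j+m_j)$, and let $\xi_j$ be the sum over $[n_j+m_j,n_{j+1})$. The second block has length $\ell_j\sim\frac32j^{1/2}$. At each $b\in\S_p$, Proposition \ref{prop:cond} gives
\begin{gather*}
\E(\zeta_j\mid\F_{n_j-m_j})=pm_j\textstyle\int\varphi\,d\mu_b+O(j^{-2}),\\
\E(\xi_j\mid\F_{n_j})=p\ell_j\textstyle\int\varphi\,d\mu_b+O(j^{-2}),\qquad\operatorname{Var}(\xi_j\mid\F_{n_j})=p\ell_j(\sigma_b^2+o(1)).
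\end{gather*}

The variables $\zeta_j-\E(\zeta_j\mid\F_{n_j-m_j})$ are martingale differences bounded by $Cm_j$. By Azuma's inequality, their partial sums are almost surely $O(j^{3/5})=o(\sqrt{n_j})$.

Let $\theta>0$, and let $(e_j)_j$ be independent fair signs, independent of the parameter. Put
$$d_j=\xi_j-\E(\xi_j\mid\F_{n_j})+\theta\sqrt{\ell_j}\,e_j.$$
At every parameter $|d_j|\le Cn_j^{1/3}$ and $s_j^2\ge c\theta^2n_j$, so Stout's theorem applies. On $\S_p$ we have $s_j^2\sim(p\sigma_b^2+\theta^2)n_j$. After division by $(2n_j\log\log n_j)^{1/2}$, the signs contribute at most $\theta+o(1)$ in absolute value, by the same theorem. Letting $\theta\to0$ along a sequence, we find that for almost every $b\in\S_p$,
$$\limsup_{j\to\infty}\frac{\sum_{n<n_j}\big(\psi_n(b)-p\int\varphi\,d\mu_b\big)}{\sqrt{2n_j\log\log n_j}}=\sqrt p\,\sigma_b.$$
Up to $O(1)$, the numerator is the centred sum of $\varphi(c_n)$ over $n\le pn_j$. Since $n_{j+1}-n_j=O(n_j^{1/3})$, the theorem follows.
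\end{proof}

\begin{remark}
Theorem \ref{thm:B} also covers typical points of a fixed map. Let $T$ be a $C^2$ map with finitely many critical points, all non-flat. Suppose it has an acip on an invariant interval $K$ which satisfies (A3) and (A4) and has positive Lyapunov exponent. Take $A=K$, $T_a=T$ and $x_0(a)=a$, so that $x_n'=D_n$. By Birkhoff's theorem and the Borel-Cantelli lemma, almost every $a$ is admissible. So almost every unfolded orbit of $T$ has Poissonian correlations of all orders.
\end{remark}

\begin{remark}
We have only considered the scale $1/N$. It is natural to expect the unfolded critical orbit to have the pair correlation statistics of an independent sequence at every scale $N^{-\beta}$ with $0<\beta<2$, as typical orbits of Gibbs-Markov maps do \cite{BT}. Reaching the whole range by our method would require a good explicit exponent in Lemma \ref{lem:early}, and we leave this open.
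\end{remark}

\begin{thebibliography}{ABTY}

\bibitem[AB]{AB} C.\ Aistleitner, S.\ Baker, \emph{On the pair correlations of powers of real numbers,} Israel J. Math. \textbf{242} (2021) 243--268.

\bibitem[ABTY]{ABTY} C.\ Aistleitner, S.\ Baker, N.\ Technau, N.\ Yesha, \emph{Gap statistics and higher correlations for geometric progressions modulo one,} Math. Ann. \textbf{385} (2023) 845--861.

\bibitem[AB+]{ABC} N.\ \'Alvarez, V.\ Becher, E.\ Cesaratto, M.\ Mereb, Y.\ Peres, B.\ Weiss, \emph{Poisson genericity in numeration systems with exponentially mixing probabilities,} arXiv:2411.04116.

\bibitem[ABP]{ABP} M.\ Aspenberg, V.\ Baladi, T.\ Persson, \emph{A parameter ASIP for the quadratic family,} Ergodic Theory Dynam. Systems \textbf{45} (2025).

\bibitem[AM1]{AM1} A.\ Avila, C.G.\ Moreira, \emph{Statistical properties of unimodal maps: the quadratic family,} Ann. of Math. (2) \textbf{161} (2005) 831--881.

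\bibitem[AM2]{AM2} A.\ Avila, C.G.\ Moreira, \emph{Statistical properties of unimodal maps: physical measures, periodic orbits and pathological laminations,} Publ. Math. IH\'ES \textbf{101} (2005) 1--67.

\bibitem[BT]{BT} S.\ Baker, M.\ Todd, \emph{Pair correlation statistics for dynamical systems,} arXiv:2606.17880.

\bibitem[BC]{BC} M.\ Benedicks, L.\ Carleson, \emph{On iterations of $1-ax^2$ on $(-1,1)$,} Ann. of Math. (2) \textbf{122} (1985) 1--25.

\bibitem[BLS]{BLS} H.\ Bruin, S.\ Luzzatto, S.\ van Strien, \emph{Decay of correlations in one-dimensional dynamics,} Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{36} (2003) 621--646.

\bibitem[By]{Byl} M.\ Bylund, \emph{Critical recurrence in the real quadratic family,} Ergodic Theory Dynam. Systems \textbf{43} (2023).

\bibitem[C]{Col} P.\ Collet, \emph{Statistics of closest return for some non-uniformly hyperbolic systems,} Ergodic Theory Dynam. Systems \textbf{21} (2001) 401--420.

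\bibitem[HH]{HH} P.\ Hall, C.C.\ Heyde, \emph{Martingale limit theory and its application,} Academic Press, 1980.

\bibitem[J]{Jak} M.\ Jakobson, \emph{Absolutely continuous invariant measures for one-parameter families of one-dimensional maps,} Comm. Math. Phys. \textbf{81} (1981) 39--88.

\bibitem[KN]{KN} G.\ Keller, T.\ Nowicki, \emph{Spectral theory, zeta functions and the distribution of periodic points for Collet-Eckmann maps,} Comm. Math. Phys. \textbf{149} (1992) 31--69.

\bibitem[KKP]{KKP} M.\ Kirsebom, P.\ Kunde, T.\ Persson, \emph{Visiting time statistics,} arXiv:2608.01453.

\bibitem[KR]{KR} P.\ Kurlberg, Z.\ Rudnick, \emph{The distribution of spacings between quadratic residues,} Duke Math. J. \textbf{100} (1999) 211--242.

\bibitem[Le]{Lev} G.\ Levin, \emph{On an analytic approach to the Fatou conjecture,} Fund. Math. \textbf{171} (2002) 177--196.

\bibitem[Ly]{Lyu} M.\ Lyubich, \emph{Almost every real quadratic map is either regular or stochastic,} Ann. of Math. (2) \textbf{156} (2002) 1--78.

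\bibitem[MS]{MS} W.\ de Melo, S.\ van Strien, \emph{One-dimensional dynamics,} Springer, 1993.

\bibitem[NS]{NvS} T.\ Nowicki, S.\ van Strien, \emph{Invariant measures exist under a summability condition for unimodal maps,} Invent. Math. \textbf{105} (1991) 123--136.

\bibitem[PS]{PS} W.\ Philipp, W.\ Stout, \emph{Almost sure invariance principles for partial sums of weakly dependent random variables,} Mem. Amer. Math. Soc. \textbf{161} (1975).

\bibitem[RZ]{RZ} Z.\ Rudnick, A.\ Zaharescu, \emph{The distribution of spacings between fractional parts of lacunary sequences,} Forum Math. \textbf{14} (2002) 691--712.

\bibitem[R\"u]{Rue} L.\ R\"uschendorf, \emph{On the distributional transform, Sklar's theorem, and the empirical copula process,} J. Statist. Plann. Inference \textbf{139} (2009) 3921--3927.

\bibitem[Sc]{Sch} D.\ Schnellmann, \emph{Law of iterated logarithm and invariance principle for one-parameter families of interval maps,} Probab. Theory Related Fields \textbf{162} (2015) 365--409.

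\bibitem[St]{Sto} W.\ Stout, \emph{A martingale analogue of Kolmogorov's law of the iterated logarithm,} Z. Wahrsch. Verw. Gebiete \textbf{15} (1970) 279--290.

\bibitem[T]{Tsu} M.\ Tsujii, \emph{Positive Lyapunov exponents in families of one dimensional dynamical systems,} Invent. Math. \textbf{111} (1993) 113--137.

\bibitem[Y]{You} L.-S.\ Young, \emph{Recurrence times and rates of mixing,} Israel J. Math. \textbf{110} (1999) 153--188.

\end{thebibliography}
\end{document}
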